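\documentclass{article}
\usepackage{amsmath,amsfonts,amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{remark}{Remark}
\newenvironment{proof}[1][Proof]{\noindent\textbf{#1.} }{\ \rule{0.5em}{0.5em}\medskip}
\newcommand{\R}{\mathbf{R}}
\newcommand{\T}{\mathbf{T}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\jv}{\langle v\rangle}
\begin{document}

\title{Small smooth perturbations and the time reversal of nonlinear Landau damping}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the one-dimensional Vlasov--Poisson system on the circle. We prove that Landau damping can be undone completely by an arbitrarily small smooth change of the initial datum. Let $F$ be a solution, of any size, with a positive algebraic tail in velocity and with an electric field that decays faster than every power of time. Then there are solutions whose data converge to $F(0)$ with all derivatives and which, at a late time, retrace $F$ backwards with an $L^1$ error tending to zero. The same holds, in the Schwartz topology, for all small Gevrey perturbations of a Penrose stable equilibrium. In particular, data arbitrarily close to a slightly modulated Maxwellian lose their field and later return to their initial state. No external force is used. The reversal is made by a short pulse of the self-consistent field, whose shape is given by a Blaschke product.
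\end{abstract}

\section{Introduction}

Electrons moving on the circle $\T=\R/2\pi\Z$ in a fixed uniform background of ions are described by the Vlasov--Poisson system
\begin{equation}\label{vp}
\partial_tf+v\partial_xf-E\partial_vf=0,\qquad \partial_xE=1-\int_\R f\,dv .
\end{equation}
Here $f\ge0$ has mean density one, and $E=-\partial_x\phi$ with $\phi$ periodic. Other periods reduce to $2\pi$ by scaling. The system is reversible. Put $\cR u(x,v)=u(-x,v)$. If $F$ is a solution with field $E$, then $\cR F(-t)$ is a solution with field $-E(-t,-x)$.

Landau \cite{landau} found that the field decays in spite of this reversibility. Mouhot and Villani \cite{mv} proved nonlinear damping for small analytic perturbations of equilibria that are stable in the sense of Penrose \cite{penrose}. The regularity was later lowered to Gevrey classes \cite{bmm,gnr}, down to the Gevrey-3 class \cite{ipww}. At the other end, Lin and Zeng \cite{lz} showed that undamped BGK waves \cite{bgk} lie arbitrarily close to every equilibrium in $H^s$ for $s<\frac32$. For $s>\frac32$ they proved that a solution which stays in a small $H^s$ ball around a stable equilibrium must damp, and they suggested that the dynamics of such data might be simple.

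The known obstruction at high regularity is the plasma echo \cite{gom}. Bedrossian \cite{bed} constructed long chains of echoes from small Sobolev data. Zillinger \cite{zil} analysed these chains for the linearization at an inhomogeneous solution. Recently Luo \cite{luo} obtained infinitely many chains in one solution, and Zhao and Zi \cite{zz} showed that the amplification survives weak collisions. These works exhibit growth of high order norms. They do not show that a fixed part of the damped field comes back, and in \cite{luo} the solution still scatters and its field decays.

We show that the whole solution can come back. Let
\[
\|u\|_{s,m}=\max_{|\alpha|\le s}\ \sup_{\T\times\R}\ \jv^m|\partial^\alpha u|,
\]
and let $X_m$ be the Fr\'echet space defined by these norms for all $s$. We call a solution \emph{rapidly damped} if $\|E(t)\|_{C^N}=O(t^{-N})$ as $t\to+\infty$, for every $N$.

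\begin{theorem}\label{thm1}
Let $m\ge4$ be an integer. Let $F$ be a rapidly damped solution of (\ref{vp}) with $F(0)\in X_m$ and $F(0)\ge c\jv^{-m}$ for some $c>0$. Then there are solutions $f_n$ of (\ref{vp}) with nonnegative Schwartz data, and times $T_n\to+\infty$, such that $f_n(0)\to F(0)$ in $X_{m-1}$ and
\begin{equation}\label{rev}
\sup_{|t|\le t_*}\|f_n(T_n+t)-\cR F(-t)\|_{L^1}\to0\qquad\text{for every }t_*>0 .
\end{equation}
\end{theorem}

Neither smallness nor stability is assumed. The $f_n$ are uniformly bounded, so (\ref{rev}) holds in every $L^p$ with $p<\infty$. It also implies that $E_n(T_n+t,x)\to-E(-t,-x)$ locally uniformly. The lower bound on $F(0)$ serves only to keep $f_n$ nonnegative, and near a stable equilibrium it can be removed.

Fix $\lambda\in(0,1]$. Let $\mu(v)\ge0$ be a Schwartz function of integral one such that
\begin{equation}\label{pen}
|\hat\mu(\eta)|+|\hat\mu'(\eta)|\le Ce^{-2\lambda|\eta|^{1/3}},\qquad
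\inf_{k\ne0,\ \operatorname{Re}z\ge0}\Big|1+\int_0^\infty e^{-zt}t\,\hat\mu(kt)\,dt\Big|>0 .
\end{equation}
The Maxwellian is an example. Put $\|u\|_{\mathcal G}=\sum_{a=0,1}\|e^{\lambda\langle\nabla_{x,v}\rangle^{1/3}}(v^au)\|_{L^2}$. By \cite[Theorem 1.1]{ipww}, there is $\kappa_0>0$ such that every datum with mean density one and $\|F(0)-\mu\|_{\mathcal G}<\kappa_0$ gives a solution with $\|E(t)\|_{C^N}\le C_Ne^{-ct^{1/3}}$ for all $N$.

\begin{theorem}\label{thm2}
Assume (\ref{pen}). Let $F(0)\ge0$ be a Schwartz function of mean density one with $\|F(0)-\mu\|_{\mathcal G}<\kappa_0$. Then there are solutions $f_n$ of (\ref{vp}) with nonnegative Schwartz data, and times $T_n\to+\infty$, such that $f_n(0)\to F(0)$ in the Schwartz topology and (\ref{rev}) holds.
\end{theorem}

Data that are even in $x$ therefore recur. We state this for the standard example.

\begin{corollary}\label{cor1}
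Let $\mu$ be the Maxwellian, let $\varepsilon>0$ be small, and let $F(0)=\mu(v)(1+\varepsilon\cos x)$. There are nonnegative solutions with $f_n(0)\to F(0)$ in the Schwartz topology, and times $T_n\to+\infty$, such that $f_n(T_n+t)\to F(t)$ in $L^1$, locally uniformly in $t$. In particular $\|E_n(T_n)\|_{L^\infty}\to\varepsilon=\|E(0)\|_{L^\infty}$.
\end{corollary}

The weak norm at the time of return matters in our proof, because a set of small measure is not brought back. For the uniform norm, Nadirashvili \cite{nad} showed that the two-dimensional Euler equation has wandering neighborhoods.

The next statement says that rapid damping of a dense set of data would exclude damping of the typical datum. Let $\mathcal D$ be the closure in $X_{m-1}$ of the nonnegative Schwartz functions of mean density one.

\begin{corollary}\label{cor2}
Let $\mathcal U\subset\mathcal D$ be relatively open, and suppose that the data satisfying the assumptions of Theorem \ref{thm1} are dense in $\mathcal U$. Then for a residual set of data in $\mathcal U$,
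\[
\liminf_{t\to+\infty}\|f(t)-\cR f(0)\|_{L^1}=0,\qquad
\limsup_{t\to+\infty}\|E(t)\|_{L^\infty}\ge\|E(0)\|_{L^\infty}.
\]
\end{corollary}

We point out what is not proved. We do not know whether a nonempty $\mathcal U$ as in Corollary \ref{cor2} exists, and we do not control $f_n$ long after $T_n$. So we do not obtain a single one-dimensional solution with small $H^s$ datum, $s>\frac32$, whose field fails to tend to zero. That part of the question raised in \cite{lz} is not settled here.

We now describe the proof. After free streaming for a time $T$, a velocity kick of size $1/T$ that is linear in $x$ acts as a lens and refocuses the initial state at time $2T$. This is the principle of the spin echo \cite{hahn} and of the quadrupole echo in accelerators \cite{sk}. Three difficulties arise when the plasma has to do this by itself.

First, the kick must be periodic. A smoothed sawtooth produces further echoes before time $2T$. Their fields are much larger than the kick, and they would ruin the focusing. We choose a kick whose phase is a Blaschke product. Holomorphy then places every unwanted echo in the past.

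Second, the kick must come from the datum. Inserted directly, it would have size $T^{-1}$ at velocity frequency $T$, which is not small in $C^1$. We generate it as the echo of an earlier pulse that is $T$ times weaker, and we repeat this. The gain is the one found in the echo chains of \cite{mv,bed}. Here the chain is solved backwards, and all the secondary echoes are cancelled as well. This gives an approximate solution with error $T^{-p}$, for any $p$.

Third, the same chains amplify errors faster than any power of $T$, so an approximate solution need not stay near the true solution with the same datum. We show instead that it stays near a true solution with a slightly different datum. The proof is by duality, as in control theory; see \cite{glass} for the control of (\ref{vp}) by sources. The dual problem is an X-ray transform along the characteristics. We treat it with the energy identity of Mukhometov and Pestov \cite{muk,pu}, which requires the absence of conjugate points.

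One inequality explains why these steps are compatible. The phase $\Theta$ of a Blaschke product is strictly increasing. This makes the Toeplitz operators in the second step positive. It also makes the lens slightly too weak to focus exactly, so there are no conjugate points in the third step. Yet $\Theta$ can be as close to a multiple of $2\pi$ as we like outside a set of small measure, and so the reversal can be as accurate as we like.

Section 2 constructs the approximate solution. Section 3 corrects it to an exact one. Section 4 proves the theorems. The appendix contains two auxiliary lemmas.

We use the following notation. For $u(x,v)$, let $\cP u=\partial_x^{-2}\int u\,dv$, where $\partial_x^{-1}$ discards the mean and returns a function of mean zero. Put
\[
\cL_\phi=\partial_t+v\partial_x+\phi_x\partial_v .
\]
From now on a \emph{solution} is a function $f$ with $\cL_\phi f=0$ and $\phi=\cP f$, of any mass. The mass is normalized at the end of Section 4. We write $\hat u(\eta)=\int ue^{-i\eta v}dv$, and subscripts denote Fourier coefficients in the periodic variables. The cutoff $\theta$ is smooth and even, with $0\le\theta\le1$, $\theta=1$ on $[-1,1]$ and support in $[-2,2]$. Constants $C$ never depend on $T$.

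\section{Approximate reversal by a train of pulses}

We call a real function $g=\sum_{|l|\le L}g_l(v)e^{ilx}$, $L\ge1$, a \emph{dark state} if
\begin{equation}\label{dark}
\begin{gathered}
|\partial_v^ng_l|\le C_n\jv^{-m-n},\qquad g\ge c\jv^{-m},\qquad |g_L|\ge c\jv^{-m},\\
\hat g_l(\eta)=0\quad\text{for }l\ge1,\ \eta\ge0 .
\end{gathered}
\end{equation}
By the last condition, $g(x-vt,v)$ has no field for $t\ge0$. Field-free backgrounds of a similar kind are used in \cite{zil}. In this section $g$ is fixed, $T$ is large, $h=1/T$ and $t\in[-T,T]$.

Let $\Gamma=\{(k,j)\in\Z^2:\ k\ge1,\ -k<j\le k\}$. A \emph{train} is a family $\chi=(\chi_{kj}(v))_{(k,j)\in\Gamma}$, which may depend on $T$. We write $\chi=O(\varepsilon)$ if $|\partial_v^n\chi_{kj}|\le C_{n,N}\,\varepsilon\,k^{-N}\jv^{-N}$ for all $n,N$. With $\tau=kt-jT$, define
\begin{align*}
\phi_\chi(t,x)&=\frac h{2\pi}\sum_\Gamma k\,\hat\chi_{kj}(\tau)e^{ikx}+\text{c.c.},\\
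H_\chi(t,z,w,v)&=\frac1{2\pi}\sum_\Gamma k\,\hat\chi_{kj}(\tau)e^{iv\tau}e^{i(kz+jw)}+\text{c.c.}
\end{align*}
The term $(k,j)$ is a pulse at time $jT/k$. Its integral over $t\in\R$ in $H_\chi$ is $\chi_{kj}(v)e^{i(kz+jw)}$. We have $\phi_\chi(t,z+vt)=hH_\chi(t,z,Tv,v)$, and if $\chi=O(\varepsilon)$ then
\begin{equation}\label{int}
\int\|H_\chi(t)\|_{C^n}dt\le C_n\varepsilon,\qquad
\int\|\partial_t^a\partial_x^b\phi_\chi(t)\|_{L^\infty}dt\le C_{a,b}\,h\varepsilon .
\end{equation}

Next we define the lens. Fix $\delta\in(0,1)$, write $\zeta=e^{iz}$, and put
\[
\beta(v)=e^{-\delta(1+iv)^{1/2}},\qquad B=\frac{\zeta^2+\beta}{1+\bar\beta\zeta^2},\qquad
\alpha=2\operatorname{Im}\log(1+\beta\bar\zeta^2).
\]
The function $\beta$ is Schwartz, and $|\beta|\le e^{-\delta}$. It is bounded and holomorphic in the lower half-plane, so $\hat\beta(\eta)=0$ for $\eta\ge0$. Moreover $B=e^{i\Theta}$ with $\Theta=2z+\alpha$, and
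\begin{equation}\label{theta}
\Theta_z=\frac{2(1-|\beta|^2)}{|\zeta^2+\beta|^2}\ge1-e^{-\delta}>0 .
\end{equation}
Since $\alpha$ has mean zero in $z$, there is a train $\chi^*=O(1)$, with only the terms $j=0$, such that $\int_\R\partial_zH_{\chi^*}dt=\alpha$.

\begin{proposition}\label{approx}
For every $p\ge1$ there is a train $\chi=\chi^*+O(h^{3/4})$ such that the solution of $\cL_{\phi_\chi}\bar f=0$, $\bar f(-T)=g$, satisfies
\[
\sup_{|t|\le T}\|\cP\bar f-\phi_\chi\|_{C^n}\le C_nh^p\quad\text{for all }n,\qquad
\|\bar f(T)-\cR g\|_{L^1}\le\epsilon(\delta)+Ch^{3/4}.
\]
Here $\epsilon(\delta)\to0$ as $\delta\to0$.
\end{proposition}

Let $\chi=O(1)$, let $\bar f$ be as in the proposition, and let $\rho=\int\bar f\,dv$. Then $\bar f(t,z+vt,v)=G(t,z,Tv,v)$, where $G$ is periodic in $(z,w)$ and solves
\begin{equation}\label{G}
\partial_tG+\{H_\chi,G\}_w+h\{H_\chi,G\}_v=0,\qquad G(-T)=g(z-w,v).
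\end{equation}
Here $\{a,b\}_w=a_zb_w-a_wb_z$, and $\{a,b\}_v$ is defined in the same way. For functions of $(z,w,v)$, the symbol $O(\varepsilon)$ refers to all the norms $\|\cdot\|_{n,m}$, uniformly in $t$. By (\ref{int}), the flow of (\ref{G}) has bounded derivatives of all orders and moves $v$ by $O(h)$. Hence $G=O(1)$.

We call a quantity \emph{negligible} if it is $O(h^Nk^{-N})$ for all $N$. We call $(k,j,t)$ \emph{active} if $(k,j)\in\Gamma$, $k\le T^{1/4}$ and $|kt-jT|\le T^{1/4}$.

\begin{lemma}\label{dens}
Let $\chi=O(1)$ and $k\ge1$. Then $\rho_k(t)=\sum_j\hat G_{kj}(t,kt-jT)$, and the sum of the terms that are not active is negligible. Moreover
\begin{equation}\label{time}
|\partial_t^n\rho_k(t)|\le C_{n,N}\,k^{-N}(1+ht)^{-n}.
\end{equation}
\end{lemma}

\begin{proof}
The formula follows by expanding $G$ in Fourier series, and $\hat G_{kj}(t,\tau)$ decays rapidly in $k$, $j$ and $\tau$. For $|j|>k$ we have $|\tau|\ge T$. So only the term $j=-k$ with $t+T\le T^{1/4}$ remains to be considered. Up to that time, each pulse $(k',j')$ has either $k'>T^{1/4}$ or $|\tau|\ge T/2$. Thus $G(t)-G(-T)=O(h^N)$ for all $N$. The contribution of $G(-T)$ is $\hat g_k(k(t+T))=0$.

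To prove (\ref{time}), write $\phi=\phi_\chi$ and use the vector fields
\[
Z_1=\partial_x,\qquad Z_2=h\partial_v+ht\partial_x,\qquad Z_3=(1+ht)\partial_t-hv\partial_v .
\]
Their commutators with $\cL_\phi$ are
\[
\phi_{xx}\partial_v,\qquad ht\phi_{xx}\partial_v,\qquad
-h\cL_\phi+\big((1+ht)\phi_{xt}+2h\phi_x\big)\partial_v ,
\]
and $\partial_v=T(Z_2-htZ_1)$. By induction and (\ref{int}), for any product $Z^\gamma$ of these fields, $\cL_\phi Z^\gamma\bar f$ is a combination of the $Z^{\gamma'}\bar f$ with $|\gamma'|\le|\gamma|$, with coefficients bounded in $L^1_tL^\infty_x$. All three fields are tangent to $t=-T$, where (\ref{dark}) gives $|Z^\gamma\bar f|\le C\jv^{-m}$. By Gronwall's inequality along characteristics, this bound holds for all $t$. Finally $\int Z_3u\,dv=((1+ht)\partial_t+h)\int u\,dv$, which gives (\ref{time}).
\end{proof}

We now compute the response to an additional small train. Let $\cH$ be the Hardy space of the disc in the variable $\zeta$, let $\langle\cdot,\cdot\rangle$ be the normalized inner product in $z$, and let $D=-i\partial_z$. For $(k,j)\in\Gamma$ put
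\[
e_{kj}=\zeta^{k+j}\quad(j\le0),\qquad e_{kj}=\zeta^{k-j}B^j\quad(j\ge1).
\]
For fixed $j$ and $v$, these functions form an orthonormal basis of $\mathcal V_j$, where $\mathcal V_j=\zeta\cH$ for $j\le0$ and $\mathcal V_j=B^j\cH$ for $j\ge1$. For a train $\chi$, write $\chi_j=\sum_k\chi_{kj}e_{kj}$ and
\[
(\cM\chi)_{kj}=\sum_{l=1}^Ll\,\overline{g_l}\,\langle D\chi_{j-l},e_{kj}\rangle .
\]

\begin{lemma}\label{resp}
Let $\chi=\chi^*+O(h^{3/4})$ and $\chi'=O(\varepsilon)$, with $\varepsilon\le h^{3/4}$. Let $G$ and $G'$ solve (\ref{G}) for $\chi$ and $\chi+\chi'$. Then $G'-G=G^1+O(\varepsilon h^{3/4})$, where $G^1=O(\varepsilon)$. For active $(k,j,t)$, the difference $G^1_{kj}(t)-(\cM\chi')_{kj}$ is negligible.
\end{lemma}

\begin{proof}
Put $\alpha^t=\int_{-T}^t\partial_zH_{\chi^*}dt'$, $Y=w-z-\alpha^t$ and $G^*=g(-Y,v)$. Since $H_{\chi^*}$ does not depend on $w$, the operator $\partial_t+\{H_{\chi^*},\cdot\}_w$ annihilates $z$, $Y$ and $v$. Comparing transport equations and using (\ref{int}), we get $G=G^*+O(h^{3/4})$. In the same way $G'-G=G^1+O(\varepsilon h^{3/4})$, where
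\[
\partial_tG^1+\{H_{\chi^*},G^1\}_w=-\{H_{\chi'},G^*\}_w,\qquad G^1(-T)=0 .
\]
The map $(z,w)\mapsto(z,Y)$ preserves area. In the coordinates $(z,Y,v)$ we therefore have
\[
G^1=-\partial_zS\;\partial_YG^*,\qquad S=\int_{-T}^tH_{\chi'}\,dt' .
\]

Up to $O(h^N)$ for every $N$, we have $\alpha^t=0$ for $t\le-T^{1/2}$ and $\alpha^t=\alpha$ for $t\ge T^{1/2}$. If $(k,j,t)$ is active and $j\ne0$, then $|t|\ge T^{1/2}$ and $t$ has the sign of $j$. Hence $e^{i(kz+jw)}=e_{kj}e^{ijY}$ at active times, with the same accuracy. We apply this both to the pulses in $S$ and to the coefficient $G^1_{kj}$. The conjugate pulses do not contribute, because $D\overline{e_{k'j'}}$ is orthogonal to $\cH$. So, up to a negligible error,
\begin{equation}\label{G1}
G^1_{kj}(t)=\sum_{(k',j')\in\Gamma}(j-j')\,g_{j'-j}\;c_{k'j'}(t)\,\langle De_{k'j'},e_{kj}\rangle ,
\end{equation}
where
\[
c_{k'j'}(t)=\frac1{2\pi}\int_{-\infty}^{k't-j'T}\hat\chi'_{k'j'}(\tau)e^{iv\tau}d\tau .
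\]
We may assume $k'\le T^{1/4}$. If $j'/k'\ne j/k$, then $|k't-j'T|\ge T^{3/4}-T^{1/2}$. Thus $c_{k'j'}$ may be replaced by $\chi'_{k'j'}$ when $j'/k'<j/k$, and by $0$ when $j'/k'>j/k$.

It remains to prove the following claim. If $j'\ne j$ and $\langle De_{k'j'},e_{kj}\rangle\ne0$, then $j'/k'-j/k$ is nonzero and has the sign of $j'-j$. Given this, (\ref{G1}) reduces to the terms $j'<j$, which sum to $(\cM\chi')_{kj}$.

The claim is clear if $jj'\le0$. If $j,j'<0$, then $k+j=k'+j'\ge1$, and the claim follows. If $j,j'>0$, put $q=k-j$ and $q'=k'-j'$. The inner product is the coefficient of $\zeta^q$ in
\[
\bar B^jD(\zeta^{q'}B^{j'})=\zeta^{q'}\Big(q'B^{j'-j}+\frac{j'}{j'-j}\,DB^{j'-j}\Big).
\]
For $j'>j$ the bracket is holomorphic, and it has mean zero if $q'=0$. Hence $q\ge q'$ and $q>0$, so $q'/j'<q/j$. For $j'<j$ the bracket is antiholomorphic, again with mean zero if $q'=0$. Hence $q\le q'$ and $q'>0$, so $q'/j'>q/j$. Since $j/k=(1+q/j)^{-1}$, the claim follows.
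\end{proof}

\begin{lemma}\label{solve}
For every train $y=O(\varepsilon)$ there is a train $\chi=O(\varepsilon)$ with $\cM\chi=y$.
\end{lemma}

\begin{proof}
A train is $O(\varepsilon)$ exactly when the functions $\chi_j(z,v)$ and all their derivatives are $O(\varepsilon)$ with rapid decay in $j$ and $v$. We must find $\chi_j\in\mathcal V_j$ such that the projection of $\sum_ll\,\overline{g_l}D\chi_{j-l}$ on $\mathcal V_j$ is $y_j$.

We use the orthonormal basis of $\cH$ given by
\[
b_\nu=\frac{(1-|\beta|^2)^{1/2}\zeta^aB^n}{1+\bar\beta\zeta^2},\qquad\nu=(n,a),\quad n\ge0,\quad a\in\{0,1\}.
\]
The elements with $n\ge j$ span $B^j\cH$. By (\ref{theta}) and integration by parts, smoothness in $z$ is equivalent to rapid decay of the coefficients in $n$. This remains true after differentiation in $v$. Since $b_{(0,0)}(0)=(1-|\beta|^2)^{1/2}$ is bounded below, a smooth element of $\zeta\cH$ is determined by its coefficients with $\nu\ne(0,0)$, and these can be prescribed freely.

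For each $\nu=(n,a)\ne(0,0)$ we first solve
\[
\sum_{l=1}^Ll\,\overline{g_l}\;c_{j-l,\nu}=\langle y_j,b_\nu\rangle\qquad(j\le n)
\]
for $c_{j,\nu}$, $j\le n-1$. After multiplication by $\jv^m$, this is Lemma \ref{diff} in the appendix, with the index $r=n-j$. The solution decays rapidly in $(j,n,v)$, together with its $v$-derivatives.

Next we choose $\chi_j\in\mathcal V_j$ so that
\begin{equation}\label{coef}
\langle D\chi_j,b_\nu\rangle=c_{j,\nu}\qquad\text{for }n\ge j+1,\ \nu\ne(0,0).
\end{equation}
For $j\le0$ this is possible because $D$ is invertible on $\zeta\cH$. For $j\ge1$ we take $\chi_j=B^{j+1}u$ with $u\in\cH$. If $\Pi$ is the projection on $\cH$, then (\ref{coef}) becomes
\[
Du+(j+1)\Pi(\Theta_zu)=\bar B^{j+1}\sum_{n\ge j+1}c_{j,\nu}b_\nu .
\]
By (\ref{theta}), the operator on the left is self-adjoint on $\cH$ and bounded below by $1-e^{-\delta}$. So it is invertible. Differentiating the equation in $z$ and $v$ bounds all derivatives of $u$, with losses that are polynomial in $j$.

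By (\ref{coef}), $\sum_ll\,\overline{g_l}D\chi_{j-l}$ and $y_j$ have the same coefficients for $n\ge j$, $\nu\ne(0,0)$. For $j\ge1$ this is the required identity. For $j\le0$ both functions lie in $\zeta\cH$, so they are equal.
\end{proof}

\begin{proof}[Proof of Proposition \ref{approx}]
For $k\ge1$, let $\sigma_k=\rho_k+k^2(\phi_\chi)_k$ be the error in Poisson's equation. Put $d_k(t)=\min_{-k<j\le k}|kt-jT|$, and note that $d_k\le T$. We say that the error has \emph{order} $p$ if
\[
|\sigma_k(t)|\le C_Nh^pk^{-N}\langle d_k(t)\rangle^{-N}\qquad\text{for all }N .
\]
It suffices to reach every order.

Start with $\chi=\chi^*$. Then $G=G^*+O(h)$, and $\phi_\chi$ contributes an error of order $1$. Consider $G^*_{kj}$ at active times, up to negligible terms. For $j=0$ it vanishes. For $j<0$ we have $G^*=g(z-w,v)$, which has no mode in $\Gamma$. For $j>0$ we have $G^*=g(z-w+\alpha,v)$, and the coefficient of $e^{ijw}$ is $\overline{g_j}\,\zeta^j\bar B^j$. This contains only modes $k\le j$. So the only mode in $\Gamma$ is $k=j$, with coefficient $\overline{g_j\beta^j}$. The Fourier transform of this coefficient vanishes at $\tau=j(t-T)\le0$. By Lemma \ref{dens}, the error has order $1$.

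Suppose now that $\chi=\chi^*+O(h^{3/4})$ has an error of order $p\ge1$. For $(k,j)\in\Gamma$ put
\[
\sigma_{kj}(\tau)=\theta(4\tau/T)\,\sigma_k\big((\tau+jT)/k\big),
\]
where $\tau\le0$ if $j=k$. Then $\sigma_k-\sum_j\sigma_{kj}(kt-jT)$ is negligible. On the support of $\sigma_{kj}$ we have $1+ht\ge1/(2k)$. So by (\ref{time}) all derivatives of $\sigma_{kj}$ are bounded, uniformly in $k,j,T$. Interpolation on unit intervals gives
\[
|\partial_\tau^n\sigma_{kj}|\le C_{n,N}\,h^{p-1/4}k^{-N}\langle\tau\rangle^{-N}.
\]
We extend $\sigma_{kk}$ to $\tau>0$ with the same bounds, by Seeley's extension operator \cite{seeley}. Then $\hat y_{kj}=-\sigma_{kj}$ defines a train $y=O(h^{p-1/4})$. Let $\chi'=O(h^{p-1/4})$ solve $\cM\chi'=y$.

Replace $\chi$ by $\chi+\chi'$. By Lemmas \ref{dens} and \ref{resp}, the contribution of $G^1$ cancels $\sigma_k$ up to a negligible term. The remainder in Lemma \ref{resp} has order $p+\frac12$, and $\phi_{\chi'}$ has order $p+\frac34$. The new error thus has order $p+\frac12$, and the induction continues.

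At $t=T$ we have $x=z+w$, so $z-w+\alpha=-x+\Theta$. Therefore
\[
\bar f(T,x,v)=g\big(-x+\Theta(x-Tv,v),v\big)+O(h^{3/4}\jv^{-m}).
\]
The mean of $|B-1|^2$ in $z$ is $2(1-\operatorname{Re}\beta)$. Hence we can take
\[
\epsilon(\delta)=C_g\int\jv^{-m}(1-\operatorname{Re}\beta)^{1/2}dv,
\]
which tends to zero by dominated convergence.
\end{proof}

\begin{remark}
A sinusoidal kick $\alpha=a\sin2z$ reverses the first harmonic with the Bessel factor $|J_1(a)|<0.6$, and it creates echoes of fixed size at the times $T/3,T/5,\dots$. The Blaschke lens reverses that harmonic with the factor $\beta$, and it creates no earlier echo.
\end{remark}

\section{Exact solutions near approximate solutions}

In this section the time interval is $[0,T]$. For each large $T$ we are given a smooth potential $\bar\phi$ of mean zero in $x$, and a function $\bar f$ with $\cL_{\bar\phi}\bar f=0$. We assume the following.

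\smallskip
(H1) For every $n$,
\[
\sup_t\|\bar\phi\|_{C^n}+\int_0^T\langle t\rangle\|\bar\phi\|_{C^n}dt+\|\bar f(0)\|_{n,m}\le C_n .
\]

(H2) There is $\kappa=\kappa(T)\in[0,1]$ such that, along every characteristic $X(t)$, the solution of
\[
\ddot J=\bar\phi_{xx}(t,X(t))J,\qquad J(0)=1,\quad\dot J(0)=\kappa
\]
satisfies $J\ge\frac12$ on $[0,T]$.

\begin{proposition}\label{shadow}
Let $s\ge2$. There is $A=A(s,m)$ with the following property. Assume (H1), (H2) and $\sup_t\|\cP\bar f-\bar\phi\|_{C^{s+2}}\le T^{-M}$, where $M>A$. Then for large $T$ there is a solution $f$ with
\[
\sup_{0\le t\le T}\|f(t)-\bar f(t)\|_{s,m}\le T^{A-M}.
\]
The difference $f(T)-\bar f(T)$ is a trigonometric polynomial in $x$ with Schwartz coefficients. If $\dot J(T)\ge0$ along every characteristic, we can arrange that the Fourier transform of its $k$-th coefficient vanishes for $k\eta\ge0$.
\end{proposition}

Below, $A$ is an exponent that may change from line to line. It depends only on $m$ and on the number of derivatives involved. Constants are absorbed by taking $T$ large. We write $\cL=\cL_{\bar\phi}$.

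By (H1), velocities change by $O(1)$ along characteristics. Solutions of the Jacobi equation with bounded data at $t=0$ satisfy $|J|\le C\langle t\rangle$ and $|\dot J|\le C$. The fundamental matrix has determinant one, so its inverse is also $O(T)$. By variation of constants, all derivatives of the flow between two times are bounded by $T^A$. Hence
\begin{equation}\label{tr}
\|u(t)\|_{n,m}\le T^A\Big(\|u(t')\|_{n,m}+\int_0^T\|\cL u\|_{n,m}\Big).
\end{equation}
The same holds for $\cL_{\bar\phi+\phi}$ if $\sup_t\|\phi\|_{C^{n+1}}\le T^{-2}$.

We take the correction at time $T$ in the form
\[
U\gamma=\omega(D)\big(\theta(v/R)\gamma\big),\qquad\gamma\in L^2(\T\times\R).
\]
Here $\omega(D)$ is a Fourier multiplier in $(x,v)$. In the general case its symbol is $\omega=\theta(k/K)\theta(\eta/K)$. In the case $\dot J(T)\ge0$ we multiply this symbol by $\vartheta(-Kk\eta)$, where $\vartheta$ is smooth, equal to $0$ on $(-\infty,\frac12]$ and to $1$ on $[1,\infty)$. The parameters $K$ and $R$ will be powers of $T$. Then $\|U\gamma\|_{n,m}\le T^A\|\gamma\|_{L^2}$, and $U\gamma$ has the form stated in the proposition.

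All functions of $(t,x)$ below have mean zero in $x$. For such a function $\psi$, define $u^\psi$ by
\[
\cL u^\psi=\partial_x^{-2}\psi,\qquad u^\psi(0)=0 .
\]

\begin{lemma}\label{obs}
Given $A_0$, one can choose $K$ and $R$ as powers of $T$, and an exponent $A$ depending on $A_0$, so that the following holds. If $\|\psi\|_{L^2}\ge\frac12$ and $\|\psi\|_{L^2H^3}+\|\psi_t\|_{L^2H^2}\le T^{A_0}$, then $\|U^*u^\psi(T)\|_{L^2}\ge T^{-A}$.
\end{lemma}

\begin{proof}
Write $u=u^\psi$, $\varphi=\partial_x^{-2}\psi$ and $\Psi=\partial_x^{-1}\varphi$. For large $|v|$,
\[
\varphi=\cL(\Psi/v)-\Psi_t/v+\bar\phi_x\Psi/v^2 .
\]
Integrating along characteristics gives
\begin{equation}\label{decay}
|\partial_{x,v}^\gamma u|\le T^A\jv^{-1},\qquad|\gamma|\le2 .
\end{equation}

By (H2), $q=\dot J/J$ is a smooth bounded function of $(t,x,v)$, and $\cL q=\bar\phi_{xx}-q^2$. Differentiating $\cL u=\varphi$ gives $\cL u_v=-u_x$ and $\cL u_x=\varphi_x-\bar\phi_{xx}u_v$. So $p=u_x+qu_v$ satisfies
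\begin{equation}\label{pestov}
\cL p=\varphi_x-qp,\qquad\cL(u_vp)=-p^2+\varphi_xu_v .
\end{equation}
Integrate the second identity over $|v|\le\varrho$ and let $\varrho\to\infty$. By (\ref{decay}) the boundary terms in $v$ vanish in the limit. So does the integral of $\varphi_xu_v$, since $\varphi$ does not depend on $v$. We obtain
\[
Q:=\int_0^T\!\!\iint p^2=-\iint\big(u_xu_v+qu_v^2\big)\Big|_{t=T}.
\]

Now multiply the first identity in (\ref{pestov}) by $a(t)\theta(v)\varphi_x$ and integrate by parts. Here $a$ is piecewise linear, vanishes at $0$ and $T$, and equals $1$ on $[\varepsilon,T-\varepsilon]$. This gives
\[
\|\varphi_x\|_{L^2}^2\le T^A\big(\varepsilon+\varepsilon^{-1}Q^{1/2}\big)\qquad(0<\varepsilon<1).
\]
On the other hand, $\frac14\le\|\psi\|^2_{L^2}\le\|\varphi_x\|_{L^2}\|\psi_x\|_{L^2}$. Taking $\varepsilon$ to be a suitable negative power of $T$, we conclude that $Q\ge T^{-A}$.

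Let $\hat u_k(\eta)$ be the Fourier transform of $u(T)$. In general
\[
Q\le C\sum_k\int(k^2+\eta^2)|\hat u_k|^2d\eta .
\]
If $q(T)\ge0$, the weight $k^2+\eta^2$ can be replaced by $(-k\eta)_+$. In both cases (\ref{decay}) shows that the region $\omega\ne1$ contributes at most $T^A/K$. Hence $Q\le CK^2\|\omega(D)u(T)\|_{L^2}^2+T^A/K$. If $K$ is a large power of $T$, then $\|\omega(D)u(T)\|_{L^2}\ge T^{-A}$. By (\ref{decay}) again, $|\omega(D)u(T)|\le T^A\jv^{-1}$. Since $U^*=\theta(v/R)\omega(D)$, it suffices to take $R$ to be a large power of $T$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{shadow}]
\emph{The linearized problem.} Define $\cK\phi=\cP f_1$ and $\cB\gamma=\cP f_2$, where
\[
\cL f_1=-\phi_x\bar f_v,\quad f_1(T)=0;\qquad\cL f_2=0,\quad f_2(T)=U\gamma .
\]
The operator $\cL$ is a derivation of the bracket $\{a,b\}=a_xb_v-a_vb_x$. So $f_1=-\{b,\bar f\}$, where $\cL b=\phi$ and $b(T)=0$. Integration by parts gives
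\[
\cK\phi=-\partial_x^{-1}\int b\,\bar f_v\,dv,\qquad
\cK^*\psi=-\partial_x\int u^\psi\bar f_v\,dv,\qquad
\cB^*\psi=U^*u^\psi(T).
\]
Also $\cK^*\psi=-\int\{u^\psi,\bar f\}dv$, and $\cL\{u^\psi,\bar f\}$ has zero integral in $v$. Hence
\[
\partial_t\cK^*\psi=\partial_x\int v\{u^\psi,\bar f\}\,dv .
\]
The flow preserves measure and moves velocities by $O(1)$. Therefore $\|\jv^{-1}\partial^\gamma b(t)\|_{L^2}\le T^A\|\phi\|_{L^2H^{|\gamma|}}$, and the same bound relates $u^\psi$ to $\partial_x^{-2}\psi$. With (\ref{tr}) for $\bar f$, we get, for $n\ge0$,
\begin{equation}\label{gain}
\begin{gathered}
\|\cK\phi\|_{L^\infty H^{n+1}}\le T^A\|\phi\|_{L^2H^n},\\
\|\cK^*\psi\|_{L^2H^{n+1}}+\|\partial_t\cK^*\psi\|_{L^2H^n}\le T^A\|\psi\|_{L^2H^n}.
\end{gathered}
\end{equation}

We claim that
\begin{equation}\label{dual}
\|(1-\cK^*)\psi\|_{L^2}+\|\cB^*\psi\|_{L^2}\ge T^{-A}\|\psi\|_{L^2}.
\end{equation}
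Let $\|\psi\|_{L^2}=1$ and $\psi'=(\cK^*)^3\psi$. By (\ref{gain}), $\psi'$ satisfies the upper bound in Lemma \ref{obs} with a fixed $A_0$. This determines $K$ and $R$. Moreover $\|\psi-\psi'\|_{L^2}\le T^A\|(1-\cK^*)\psi\|_{L^2}$. Suppose the first term in (\ref{dual}) is smaller than a sufficiently negative power of $T$. Then $\|\psi'\|_{L^2}\ge\frac12$, and Lemma \ref{obs} bounds $\cB^*\psi'$ from below. Since $\|\cB^*\|\le T^A$, it also bounds $\cB^*\psi$ from below. This proves (\ref{dual}).

By (\ref{dual}), the map $(\phi,\gamma)\mapsto(1-\cK)\phi-\cB\gamma$ has a linear right inverse $\mathcal S$ on $L^2$, of norm at most $T^A$. Let $Y_r=L^\infty(0,T;C^r)$. If $(\phi,\gamma)=\mathcal S\sigma$, then $\phi=\sigma+\cB\gamma+\cK\phi$. For $\sigma\in Y_r$, repeated use of (\ref{gain}) gives $\phi\in L^2H^r$, and then $\cK\phi\in L^\infty H^{r+1}\subset Y_r$. Thus
\begin{equation}\label{S}
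\|\phi\|_{Y_r}+\|\gamma\|_{L^2}\le T^A\|\sigma\|_{Y_r}.
\end{equation}

\emph{The nonlinear problem.} Let $r=s+2$, and suppose $\|\phi\|_{Y_r}+\|\gamma\|_{L^2}\le\varepsilon\le T^{-2}$. Let $f$ solve $\cL_{\bar\phi+\phi}f=0$ with $f(T)=\bar f(T)+U\gamma$, and put $\tilde f=f-\bar f$. Since $\cL_{\bar\phi+\phi}\tilde f=-\phi_x\bar f_v$, (\ref{tr}) gives $\|\tilde f\|_{r-1,m}\le T^A\varepsilon$. Define $\mathcal N(\phi,\gamma)=\cP f_3$, where
\[
\cL f_3=-\phi_x\tilde f_v,\qquad f_3(T)=0 .
\]
Then $\cP\tilde f=\cK\phi+\cB\gamma+\mathcal N$. So $f$ is a solution provided that
\begin{equation}\label{fix}
(\phi,\gamma)=\mathcal S\big(\cP\bar f-\bar\phi+\mathcal N(\phi,\gamma)\big).
\end{equation}
The operator $\cP$ gains two derivatives, so $\|\mathcal N\|_{Y_r}\le T^A\varepsilon^2$.

Take two such pairs, at distance $d$ in $Y_{r-1}\times L^2$. By (\ref{tr}), the corresponding functions $\tilde f$ differ by at most $T^Ad$ in $\|\cdot\|_{r-2,m}$. Hence the values of $\mathcal N$ differ by at most $T^A\varepsilon d$ in $Y_{r-1}$. Choose $\varepsilon=T^{A_1-M}$, with $A_1$ larger than the exponent in (\ref{S}). If $M$ is large enough in terms of $s$ and $m$, the right side of (\ref{fix}) maps the ball of radius $\varepsilon$ into itself and contracts the distance $d$. The iterates converge in $Y_{r-1}\times L^2$, and the functions $\tilde f$ converge in $\|\cdot\|_{s,m}$. The limit is the required solution. It is smooth by Lemma \ref{cauchy}, because $f(T)\in X_m$.
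\end{proof}

\section{Reversal of damped solutions}

We first combine the two previous sections.

\begin{proposition}\label{mirror}
Let $g$ be a dark state, $s\ge2$ and $\varepsilon>0$. For all large $T$ there is a nonnegative solution $f$ with
\[
\|f(-T)-g\|_{s,m}\le T^{-1},\qquad\|f(T)-\cR g\|_{L^1}\le\varepsilon .
\]
\end{proposition}

\begin{proof}
Fix $\delta$ with $\epsilon(\delta)<\varepsilon/2$. Take $\bar\phi=\phi_\chi$ and $\bar f$ from Proposition \ref{approx}, with $p=A(s,m)+3$. We apply Proposition \ref{shadow} on $[-T,T]$. Condition (H1) follows from the definition of $\phi_\chi$ and (\ref{int}). We check (H2).

Consider the characteristic through $(z,v)$ at $t=0$. It satisfies $|X(t)-z-vt|\le Ch|t|$. We have
\[
\int\langle t\rangle\|\phi_{\chi^*}\|_{C^3}dt\le Ch,\qquad
\int\|\phi_{\chi-\chi^*}\|_{C^2}dt\le Ch^{7/4},
\]
and $\int_\R\partial_x^2\phi_{\chi^*}(t,z+vt)\,dt=h\alpha_z=h(\Theta_z-2)$. Take $J(-T)=1$ and $\dot J(-T)=ah$, where $a=2/(1-e^{-\delta})$. By Gronwall's inequality, $|J|\le C$ and $|\dot J|\le Ch$. Integrating the Jacobi equation twice, we get
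\[
J(t)=1+a(1+ht)+h\max(t,0)\,(1+a)(\Theta_z-2)+O(h^{3/4}).
\]
The main term is affine on $[-T,0]$ and on $[0,T]$. Its values at $-T$, $0$ and $T$ are $1$, $1+a$ and $(1+a)\Theta_z-1$. By (\ref{theta}) all three are at least $1$. So (H2) holds for large $T$.

Proposition \ref{shadow} now gives both estimates. The solution is nonnegative because $g\ge c\jv^{-m}$.
\end{proof}

The second part of Proposition \ref{shadow} shows that a rapidly damped solution is close to one whose field vanishes after a finite time.

\begin{proposition}\label{darken}
Let $F$ be as in Theorem \ref{thm1}, $s\ge2$ and $\varepsilon>0$. There are a solution $F_1$ and a time $t_1>0$ such that $F_1(t_1)$ is a dark state and $\|F_1(0)-F(0)\|_{s,m-1}\le\varepsilon$.
\end{proposition}

\begin{proof}
Let $\bar\phi=\cP F$. By Lemma \ref{cauchy} we may move the origin of time forward by a fixed amount. So we assume that $\int_0^\infty(1+t)\|\bar\phi_{xx}\|_{L^\infty}dt\le\frac1{10}$. For $\kappa=1$, a continuity argument then gives $|\dot J-1|\le\frac15$. Thus (H2) holds on every interval $[0,T]$, and $\dot J(T)>0$.

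The profile $G(t,z,v)=F(t,z+vt,v)$ solves
\[
\partial_tG+\bar\phi_x(t,z+vt)(\partial_v-t\partial_z)G=0 .
\]
The coefficients decay rapidly in $t$ in every $C^n$. So this equation propagates the norms $\|\cdot\|_{n,m}$ and $\|\cdot\|_{n,m-1}$ in both directions, uniformly in time. In particular $G(t)$ is bounded in $X_m$, and $G(t)\ge c\jv^{-m}$ with a new $c>0$.

Let $M$ be large. Define $\tilde G$ by applying the Fourier multiplier $\theta(k/T)\theta(2\eta/T)$ to
\[
\theta(v/T^M)\,G(T)+\big(1-\theta(v/T^M)\big)\jv^{-m}.
\]
This last function is bounded in $X_m$ uniformly in $T$, so the multiplier changes it by $O(T^{-M})$ in $X_m$. Hence, for large $T$,
\[
\|\tilde G\|_{n,m}\le C_n,\qquad\tilde G\ge c'\jv^{-m},\qquad\|\tilde G-G(T)\|_{n,m-1}\le C_nT^{-M}.
\]
Let $\cL_{\bar\phi}\bar f=0$ with $\bar f(T,x,v)=\tilde G(x-vT,v)$. Then (H1) holds. Moreover $\|\bar f-F\|_{s,m-1}\le CT^{s-M}$ on $[0,T]$, so $\cP\bar f-\bar\phi=O(T^{s-M})$ in $C^{s+2}$. For large $M$ and $T$, Proposition \ref{shadow} gives a solution $f$ with $\|f(0)-F(0)\|_{s,m-1}\le\varepsilon/2$ and $f(T)\ge\frac12c'\jv^{-m}$.

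The state $f(T)$ is a trigonometric polynomial in $x$. Its nonzero modes are Schwartz. Its zero mode is a Schwartz function plus the convolution of $\jv^{-m}$ with a Schwartz function. So the derivative bounds in (\ref{dark}) hold. The Fourier transform of $\tilde G_l$ vanishes for $|\eta|\ge T$. Together with the last assertion of Proposition \ref{shadow}, this gives the last condition in (\ref{dark}).

Finally, take $L$ larger than the degree of $f(T)$, and set
\[
F_1(T)=f(T)+\varepsilon'\operatorname{Re}\big((1+iv)^{-m}e^{iLx}\big),\qquad t_1=T .
\]
The function $(1+iv)^{-m}$ is holomorphic in the lower half-plane. So $F_1(T)$ is dark for small $\varepsilon'>0$. By Lemma \ref{cauchy}, $F_1(0)\to f(0)$ in $X_m$ as $\varepsilon'\to0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm1}]
Fix $s\ge2$, $t_*>0$ and $\varepsilon>0$. By Proposition \ref{darken} and Lemma \ref{cauchy}, choose $F_1$ and $t_1$ such that $g=F_1(t_1)$ is dark and
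\[
\|F_1(0)-F(0)\|_{s,m-1}+\sup_{|t|\le t_*}\|F_1(t)-F(t)\|_{L^1}\le\varepsilon .
\]
By Proposition \ref{mirror} and a translation in time, for large $T$ there is a nonnegative solution $f$ with $\|f(t_1)-g\|_{s,m}\le T^{-1}$ and with $\|f(t_1+2T)-\cR g\|_{L^1}$ as small as we like. Put $T'=2t_1+2T$. The solution $t\mapsto\cR F_1(T'-t)$ equals $\cR g$ at time $t_1+2T$. We use Lemma \ref{cauchy} on the intervals $[0,t_1]$ and $[T'-t_1-t_*,T'+t_*]$, whose lengths do not depend on $T$. It gives
\[
\|f(0)-F(0)\|_{s,m-1}+\sup_{|t|\le t_*}\|f(T'+t)-\cR F(-t)\|_{L^1}\le3\varepsilon .
\]
Replace $f(0)$ by $\theta(v/R)f(0)$. If $R$ is large enough, Lemma \ref{cauchy} shows that this inequality persists with $4\varepsilon$. Letting $s,t_*\to\infty$ and $\varepsilon\to0$, we obtain sequences $f_n$ and $T_n$ with all the stated properties except the normalization of mass.

The mean density of $f_n$ is some $\lambda_n^2\to1$. The function $\lambda_n^{-1}f_n(t/\lambda_n,x,\lambda_nv)$ is a solution with mean density one, so it solves (\ref{vp}). With the times $\lambda_nT_n$, it has the same limits as $f_n$.
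\end{proof}

\begin{proof}[Proof of Theorem \ref{thm2}]
Fix $m\ge4$, and choose $c_m$ so that $\int c_m\jv^{-m}dv=1$. The function $\jv^{-m}$ has finite $\mathcal G$ norm. So for small $a>0$ the datum
\[
F^a(0)=(1-a)F(0)+a\,c_m\jv^{-m}
\]
satisfies $\|F^a(0)-\mu\|_{\mathcal G}<\kappa_0$. By \cite{ipww} the solution $F^a$ is rapidly damped, and Theorem \ref{thm1} applies to it. As $a\to0$, we have $F^a(0)\to F(0)$ in $X_m$. By Lemma \ref{cauchy}, also $F^a(t)\to F(t)$ in $L^1$, locally uniformly in $t$. Since $m$ is arbitrary, a diagonal argument finishes the proof.
\end{proof}

\begin{proof}[Proof of Corollaries \ref{cor1} and \ref{cor2}]
In Corollary \ref{cor1} we have $\cR F(0)=F(0)$. So $\cR F(-t)=F(t)$ by uniqueness, and Theorem \ref{thm2} applies. The initial field is $-\varepsilon\sin x$.

For Corollary \ref{cor2}, let $\mathcal U_n$ be the set of data in $\mathcal U$ such that $\|f(t)-\cR f(0)\|_{L^1}<1/n$ for some $t>n$. It is open by Lemma \ref{cauchy}, and dense by Theorem \ref{thm1}. By Baire's theorem $\bigcap_n\mathcal U_n$ is residual. The statement about $E$ follows from $\|\partial_x\cP u\|_{L^\infty}\le\|u\|_{L^1}$.
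\end{proof}

\section{Appendix}

The first lemma records standard facts about the Cauchy problem in one dimension, which go back to \cite{iord}.

\begin{lemma}\label{cauchy}
Let $m\ge3$. Every datum in $X_m$ has a unique global solution, which stays in $X_m$. Let $F$ and $f_n$ be such solutions. If $\|f_n(t)-F(t)\|_{s,m}\to0$ at one time, with $s\ge1$, then this holds at every time. For any two such solutions,
\[
\|f(t)-F(t)\|_{L^1}\le\exp\Big|\int_{t'}^t\|\partial_vF\|_{L^1}\Big|\ \|f(t')-F(t')\|_{L^1}.
\]
\end{lemma}

\begin{proof}
The field is bounded by the conserved $L^1$ norm. So velocities change by at most $C|t|$, and $\|f\|_{0,m}$ is bounded on bounded time intervals. A bound on $\|f\|_{n,m}$ controls $\phi$ in $C^{n+2}$, hence the flow in $C^{n+1}$, and hence $\|f\|_{n+1,m}$. These bounds and the usual iteration give existence. The other statements follow from
\[
\cL_{\cP f}(f-F)=-\partial_x\cP(f-F)\,\partial_vF
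\]
and Gronwall's inequality, in $\|\cdot\|_{s,m}$ or in $L^1$.
\end{proof}

The second lemma was used in Lemma \ref{solve}. The characteristic polynomial is allowed to have roots on the unit circle for some $v$. Let $\mathfrak s$ be the space of sequences $(y_r(v))_{r\ge0}$ for which all the seminorms $\sup_{r,v}\langle r\rangle^N\jv^N|\partial_v^ny_r|$ are finite.

\begin{lemma}\label{diff}
Let $p_1,\dots,p_L$ be complex functions of $v$, bounded with all their derivatives, and let $|p_L|\ge c>0$. There is a continuous linear map $y\mapsto c$ on $\mathfrak s$ such that $\sum_{l=1}^Lp_lc_{r+l}=y_r$ for all $r\ge0$.
\end{lemma}

\begin{proof}
Let $P(\xi,v)=\sum_lp_l(v)\xi^l$. Fix $r$ and $v_0$. There is a radius
\[
\varrho\in\Big[1-\frac1{r+2},\,1-\frac1{2(r+2)}\Big]
\]
whose distance from the moduli of the $L$ roots of $P(\cdot,v_0)$ is at least $c_L/(r+2)$. Then $|P|\ge c'(r+2)^{-L}$ for $|\xi|=\varrho$ and $|v-v_0|\le c'(r+2)^{-L}$, with a uniform $c'>0$. For these $v$ put
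\[
\gamma^r_n(v)=\frac1{2\pi i}\oint_{|\xi|=\varrho}\frac{\xi^{n-r-1}}{P(\xi,v)}\,d\xi .
\]
Then $\sum_lp_l\gamma^r_{n+l}=\delta_{nr}$. Since $\varrho^{-r}\le e$,
\[
|\partial_v^b\gamma^r_n|\le C_b(r+2)^{C_b}e^{-n/(2r+4)}.
\]
Glue these functions with a partition of unity in $v$ at scale $c'(r+2)^{-L}$. Both properties are preserved. The sequence $c_n=\sum_r\gamma^r_ny_r$ then solves the equation, and it depends continuously on $y$ in $\mathfrak s$.
\end{proof}

\end{document}
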